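# Optimal kernels for H-Packing for almost every H

Claude

*Autonomous unpublished manuscript*

## Abstract

H-Packing asks for $k$ vertex-disjoint copies of a fixed graph $H$ on $d$ vertices. The generic kernel has $O(k^d)$ edges and $O(k^{d-1})$ vertices. Assuming $\mathrm{NP}\not\subseteq\mathrm{coNP/poly}$, we determine both optimal exponents for every 2-connected core $H$. This class contains all cliques on at least three vertices, all odd cycles, and almost all graphs.

The optimal size is $k^{d\pm o(1)}$, which closes the gap for clique packing left open by Dell and Marx (SODA 2012). The optimal number of vertices is $k^{d/2\pm o(1)}$, although kernels that only delete vertices and edges need $k^{d-1-o(1)}$. The optimal kernel is deterministic for $d\ge4$ and randomized for the triangle. We also give a randomized kernel with $O(k\log^2k)$ elements, and a deterministic kernel with subquadratically many elements, for $d$-Set Packing.

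## 1. Introduction

Fix a connected graph $H$ with $d\ge3$ vertices. A *copy* is a subgraph isomorphic to $H$, and a *packing* is a set of vertex-disjoint copies. H-Packing asks whether a graph has a packing of size $k$. It is a special case of $d$-Set Packing, which asks for $k$ disjoint members of a family of $d$-element sets.

### Previous results

$d$-Set Packing has a kernel with $O(k^d)$ sets (Fellows et al. [11]) and $O(k^{d-1})$ elements (Abu-Khzam [1]). This gives the *generic kernel* for H-Packing, with $O(k^d)$ edges and $O(k^{d-1})$ vertices; see also Moser [18].

Dell and Marx [7] proved that, unless $\mathrm{NP}\subseteq\mathrm{coNP/poly}$, there is no kernel of size

- $O(k^{d-\varepsilon})$ for $d$-Set Packing,
- $O(k^{d-1-\varepsilon})$ for $K_d$-Packing, or
- $O(k^{2-\varepsilon})$ for H-Packing.

They asked for the tight bound for cliques, and more generally for every $H$.

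Better kernels are known for stars [19] and paths [7]. Koana and Kumabe [16] recently asked when the generic bounds can be beaten. They did so for many subdivided stars and for the paw. They also excluded size $O(k^{r-\varepsilon})$ for the star with $r$ branches of length two.

For Triangle Packing, the best kernel had $O(k^2)$ vertices, and a linear number of vertices had not been excluded. Triangle packing in tournaments does have a kernel with $k^{1+o(1)}$ vertices [5], improving [12].

Sheng and Xiao [20] recently broke the $k^{d-1}$ element bound for the covering problem $d$-Hitting Set. To our knowledge, that bound has remained the best for $d$-Set Packing.

### New results

A graph is a *core* if every homomorphism from it to itself is an automorphism. Cliques and odd cycles are cores. The proportion of $d$-vertex graphs that are 2-connected cores tends to 1 as $d\to\infty$ (see [14]). A *subgraph kernel* is a kernel that outputs a subgraph of its input, or an instance of constant size.

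**Theorem 1.** Let $H$ be a 2-connected core on $d$ vertices, and let $\varepsilon>0$. Unless $\mathrm{NP}\subseteq\mathrm{coNP/poly}$, H-Packing has none of the following, even if randomization is allowed:

- (a) a compression to $O(k^{d-\varepsilon})$ bits;
- (b) a kernel with $O(k^{d-\varepsilon})$ edges or with $O(k^{d/2-\varepsilon})$ vertices;
- (c) a subgraph kernel with $O(k^{d-1-\varepsilon})$ vertices.

We know of no earlier example of a graph $H$ for which the generic size bound was shown to be tight.

**Theorem 2.**

- (a) If $H$ is 2-connected and $d\ge4$, then H-Packing has a deterministic kernel with $k^{d/2+o(1)}$ vertices.
- (b) Triangle Packing has a randomized kernel with $O(k^{3/2}\log^3k)$ vertices, and a deterministic kernel with $k^{5/3+o(1)}$ vertices.
- (c) For every connected $H$, H-Packing has a deterministic kernel with $\tilde O(k^{(d+1)/2})$ vertices.

The three-vertex path has a linear-vertex kernel [19]. Hence the exponent $d-1$ can be beaten deterministically for every connected $H$ with $d\ge3$.

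**Theorem 3.** For every $d\ge3$, $d$-Set Packing has a randomized kernel with $O(k\log^2k)$ elements, and a deterministic kernel with $\tilde O(k^{2-1/d})$ elements.

The table lists the optimal exponents of $k$. An asterisk marks a randomized upper bound.

| Problem | Measure | Previously known range | Now |
|---|---|---|---|
| $K_d$-Packing | size | $[d-1,\ d]$ | $d$ |
| $K_d$-Packing, $d\ge4$ | vertices | $[(d-1)/2,\ d-1]$ | $d/2$ |
| Triangle Packing | vertices | $[1,\ 2]$ | $3/2$ \* |
| Other 2-connected cores | size | $[2,\ d]$ | $d$ |
| Other 2-connected cores | vertices | $[1,\ d-1]$ | $d/2$ |
| $d$-Set Packing | elements | $[1,\ d-1]$ | $1$ \* |

Like the kernels of Sheng and Xiao, ours re-encode the instance through a Boolean formula and may increase the parameter. Theorem 1(c) shows that deletions alone cannot suffice.

## 2. Conventions and tools

Hidden constants may depend on $H$ or $d$, and $\tilde O$ hides polylogarithmic factors. We assume $k\ge2$. All constructions run in polynomial time.

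A *compression* is a polynomial-time map to an equivalent instance of some fixed language, with output size bounded in terms of $k$. A *kernel* is a compression to the same problem. Randomized versions always obey the size bound and err with probability at most $1/3$. Our randomized kernels never turn a no-instance into a yes-instance.

**Fact A** (Drucker [9]; see [6, Theorem 1]). Fix $\delta>0$ and a language. Suppose a randomized polynomial-time algorithm maps any $\tau$ strings of length $s$ to one string of length $\tau^{1-\delta}\mathrm{poly}(s)$. Suppose that, with error probability at most $1/3$, the output is in the language exactly when some input string is a satisfiable formula. Then $\mathrm{NP}\subseteq\mathrm{coNP/poly}$.

**Fact B** (the sunflower kernel; see [7, 11]). Given a family of $d$-sets, one can find in polynomial time a subfamily of $O(k^d)$ sets that has $k$ disjoint members if and only if the original family does.

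A *verifier* on a set $V$ is a Boolean circuit $\Phi$ of fan-in two, with one input for each element of $V$ and possibly further *guessed* inputs. It *accepts* $W\subseteq V$ if it outputs 1 on the indicator vector of $W$ for some guess. Its size $|\Phi|$ counts inputs and gates.

Introducing a variable for each gate gives the *formula of* $\Phi$. This is a CNF of size $O(|\Phi|)$ with at most three literals per clause. Its variables include $V$, and its satisfying assignments restrict on $V$ to exactly the accepted sets.

## 3. The lower bounds

In this section $H$ is a 2-connected core. We build a graph that stores a table of $n^d$ bits, any one of which can be tested by a packing of only about $n$ copies.

The graph contains pools of up to $n^{d-1}$ vertices, far more than such a packing can cover. We therefore divide each pool into *pages* of $n$ vertices, and arrange that only one page is relevant at a time. An *eraser* occupies any prescribed part of any prescribed page. We construct erasers for larger pools from erasers for smaller ones.

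Every 2-connected graph has an st-numbering [17]. So we may take $V(H)=\{1,\dots,d\}$ such that:

- vertices $1$ and $d$ are adjacent;
- every $j<d$ has a larger neighbour;
- every $j>1$ has a smaller neighbour.

### 3.1 Coloured graphs

A *coloured graph* is a graph with a homomorphism to $H$. The image of a vertex is its *colour*.

**Lemma 4.** Let $G$ be a coloured graph.

1. Every copy consists of vertices $u_1,\dots,u_d$, with $u_j$ of colour $j$, and the edges $u_iu_j$ for $ij\in E(H)$.
2. If $G=G_1\cup G_2$ and all common vertices of $G_1$ and $G_2$ have the same colour, then every copy lies in $G_1$ or in $G_2$.

*Proof.* An embedding of $H$ followed by the colouring is a homomorphism $H\to H$, hence an automorphism. This gives part 1.

For part 2, let $j$ be the common colour. The copy minus $u_j$ is connected and avoids the common vertices. So it lies in, say, $V(G_1)\setminus V(G_2)$. Every edge of the copy has an end there, and thus belongs to $G_1$. ∎

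Vertices of colour 1 are *anchors*. A packing is *full* if it covers all anchors. A coloured graph with $k$ anchors has a packing of size $k$ exactly when it has a full packing.

A *device* is a coloured graph in which some vertices of colour 2 are declared *terminals*. Its *cost* is the total number of anchors and terminals. The next lemma lets a circuit decide which terminals to delete.

**Lemma 5.** Let $\Gamma$ be a device and $\Phi$ a verifier on its terminals. One can extend $\Gamma$ to a coloured graph $G$ with $O(|\Phi|)$ new anchors such that $G$ has a full packing if and only if $\Gamma-W$ has one for some accepted $W$. Each new anchor lies in at most three copies, and all other copies lie in $\Gamma$.

*Proof.* A *chooser with options* $S_1,\dots,S_r$ consists of a new anchor and $r$ copies of $H$ through it. The $i$-th copy contains the vertex set $S_i$, and its remaining vertices are new.

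Take the formula of $\Phi$ and add the following.

- For each clause $c$, create a colour-2 vertex $o(c,\ell)$ for every literal $\ell\in c$. Add a chooser with the options $\{o(c,\ell)\}$, $\ell\in c$.
- For each literal $\ell$, form a list $o_1,\dots,o_r$ of all vertices $o(c,\neg\ell)$. If $\ell$ is the positive literal of a terminal, include that terminal in the list. Create colour-3 vertices $e^\ell_0,\dots,e^\ell_r$. For $1\le i\le r$, add a chooser with options $\{e^\ell_{i-1}\}$ and $\{e^\ell_i,o_i\}$.
- For each variable $v$, add a chooser with options $\{e_0^v\}$ and $\{e_0^{\neg v}\}$.

Group the choosers into one gadget per clause and one per variable, the latter including both literals. Each gadget can be assembled one copy at a time, with each new copy meeting the earlier ones in a single vertex. Distinct gadgets and $\Gamma$ share only colour-2 vertices. By Lemma 4, every copy in $G$ is an option or lies in $\Gamma$.

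Given a full packing of $G$, call $\ell$ true if its variable's chooser takes $e_0^\ell$. By induction on $i$, all choosers of a true literal take their second option, so they cover its whole list. The chooser of a clause $c$ takes some $o(c,\ell)$. This vertex is on the list of $\neg\ell$, so $\ell$ is true. Hence the formula is satisfied and the set $W$ of true terminals is accepted. The vertices of $W$ are covered by options, so the anchors of $\Gamma$ are covered inside $\Gamma-W$.

Conversely, take a satisfying assignment for $W$ and a full packing of $\Gamma-W$. Let each variable and each clause choose a true literal. Use the second options for true literals and the first options for false literals. This gives a full packing of $G$. ∎

An *idle copy* at an anchor is a copy through that anchor whose other vertices are new, and whose colour-2 vertex is a terminal. To *activate* the anchor is to delete this terminal. In all devices below, every anchor has an idle copy. Hence each device has a full packing when nothing is deleted.

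### 3.2 A graph with no unintended copies

Fix a constant $m$, on which hidden constants may also depend. For $q\ge2$ put $Q=\{0,\dots,q-1\}^m$ and $n=|Q|=q^m$. We use one fact about real vectors:

$$\|v\|^2=\langle v,w\rangle=\|w\|^2\quad\Longrightarrow\quad v=w.\tag{1}$$

This use of Euclidean geometry is inspired by Behrend's construction [4] and the induced matchings of Alon, Moitra and Sudakov [2]. Dell and van Melkebeek [8] introduced Behrend-type constructions to kernel lower bounds.

Let $2\le t\le d-1$. Consider tuples $\omega=(x,p)\in Q\times Q^{t-1}$, where $p=(p_2,\dots,p_t)$, and set $p_1=0$. The *points* of $\omega$ are $x_j=x+p_j$ for $1\le j\le t$. Let $M(\omega)=(\langle x_i,x_j\rangle)_{i,j\le t}$ be their Gram matrix. Each pair $(x_j,M(\omega))$ belongs to

$$\Sigma=\{0,\dots,2q-1\}^m\times\{0,\dots,4mq^2\}^{t\times t}.$$

Note that $|\Sigma|=\kappa n$ for an integer $\kappa=O(q^{2d^2})$.

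Define a coloured graph $R_t$ whose colour classes are disjoint copies of the following sets:

- $\Sigma$, for colour 1;
- $Q^{j-2}\times\Sigma$, for colour $j$ with $2\le j\le t$;
- $Q^t$, for colour $j>t$.

Each tuple $\omega$ specifies one vertex of each colour:

$$\nu_j(\omega)=\begin{cases}\big((p_2,\dots,p_{j-1}),\ x_j,\ M(\omega)\big)&\text{if }j\le t,\\ \omega&\text{if }j>t.\end{cases}$$

In the first case, the three entries are the *page*, *point* and *matrix* of the vertex. The page is empty for $j\le2$.

Let $H_\omega$ be the copy with edges $\nu_i(\omega)\nu_j(\omega)$ for $ij\in E(H)$. The edges of $R_t$ are those of all the $H_\omega$.

**Lemma 6.** Every copy in $R_t$ is some $H_\omega$.

*Proof.* Let $u_1,\dots,u_d$ be a copy. Since $d>t$, we have $u_d=\nu_d(\omega)$ for a unique $\omega=(x,p)$. Write $M=M(\omega)$.

We first prove two statements by downward induction on $j$:

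- If $j>t$, then $u_j=\nu_j(\omega)$.
- If $j\le t$, then $u_j=\nu_j(\omega^j)$ for a tuple $\omega^j$ that has Gram matrix $M$ and agrees with $\omega$ on $p_2,\dots,p_j$.

For $j<d$, take a neighbour $l>j$ and a tuple $\omega'$ with $u_ju_l\in E(H_{\omega'})$. If $l>t$, then $\omega'=\omega$. If $l\le t$, the page and matrix of $u_l$ show that $\omega'$ has Gram matrix $M$ and agrees with $\omega$ on $p_2,\dots,p_{l-1}$. This proves both statements.

For $j\le t$, let $y_j$ be the point of $u_j$. It remains to show that $y_j=x_j$, which we do by upward induction. The edge $u_1u_d$ belongs to $H_\omega$, so $y_1=x_1$.

For $2\le j\le t$, take a neighbour $i<j$ and put $w=p_j-p_i=x_j-x_i$. The $j$-th and $i$-th points of $\omega^j$ also differ by $w$. Hence

$$\langle y_j,w\rangle=M_{jj}-M_{ij}=\langle x_j,w\rangle,$$

and so $\langle y_j-x_i,w\rangle=\|w\|^2$. The edge $u_iu_j$ comes from a tuple with Gram matrix $M$, and $y_i=x_i$. Hence

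$$\|y_j-x_i\|^2=M_{ii}-2M_{ij}+M_{jj}=\|w\|^2.$$

By (1), $y_j=x_i+w=x_j$. ∎

### 3.3 Erasers

An *eraser of order* $t$ is a device $E_t$ together with:

- distinct *output* vertices of colour $t+1$, indexed by $Q^{t-1}\times Q$;
- a set $W(p,D)$ of terminals for each $p\in Q^{t-1}$ and $D\subseteq Q$.

A full packing of $E_t-W(p,D)$ *consumes* an output if that output is deleted or covered. We require two properties.

- **(E1)** Every full packing of $E_t-W(p,D)$ consumes all outputs in $\{p\}\times D$.
- **(E2)** Some full packing of $E_t-W(p,D)$ consumes no other output.

Deleting $W(p,D)$ is called *erasing* $\{p\}\times D$.

**Lemma 7.** For $1\le t\le d-1$ one can construct, in time polynomial in $q$, an eraser of order $t$ and cost $O(nq^{2d^2(t-1)})$. A circuit of size $\tilde O(nq^{2d^2(t-1)})$ computes $W(p,D)$ from $p$ and the indicator vector of $D$.

*Proof.* For $t=1$, take $n$ isolated terminals as the outputs, and let $W(p,D)=D$.

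**Construction for $t\ge2$.** Start from $R_t$ and give every anchor an idle copy. For each $j=2,\dots,t$, split $\Sigma$ into $\kappa$ parts of size $n$. This splits colour class $j$ into $\kappa$ sets indexed by $Q^{j-2}\times Q$. Identify each of these sets with the outputs of a new eraser of order $j-1$. The terminals of these smaller erasers remain terminals. The output of $E_t$ indexed by $(p,x)$ is $\nu_{t+1}(x,p)$.

Each smaller eraser meets the rest of the graph in one colour. By Lemmas 4 and 6, every copy is an idle copy, some $H_\omega$, or a copy inside a smaller eraser.

The set $W(p,D)$ does two things.

- It activates the anchors $\nu_1(x,p)$ for $x\in D$.
- For $j=2,\dots,t$, it erases all colour-$j$ vertices of $R_t$ on page $(p_2,\dots,p_{j-1})$, except the vertices $\nu_j(x,p)$ with $x\in Q$.

**Property (E1).** A full packing restricts to a full packing of each smaller eraser. By induction, the copies it uses in $R_t$ avoid all erased vertices.

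Let $x\in D$ and $M=M(x,p)$. The activated anchor $\nu_1(x,p)$ is covered by some $H_{(x,p')}$ with $M(x,p')=M$. We show that $p'_j=p_j$ by induction on $j$.

Suppose $p'_i=p_i$ for all $i<j$. Then $\nu_j(x,p')$ lies on page $(p_2,\dots,p_{j-1})$ and is not erased. So it equals $\nu_j(x',p)$ for some $x'\in Q$. Thus $x+p'_j=x'+p_j$ and $M(x',p)=M$. Therefore

$$\langle x+p'_j,p_j\rangle=\langle x'+p_j,p_j\rangle=M_{jj}-M_{1j}=\langle x+p_j,p_j\rangle,$$

which gives $\langle p'_j,p_j\rangle=\|p_j\|^2$. Also

$$\|p'_j\|^2=M_{11}-2M_{1j}+M_{jj}=\|p_j\|^2.$$

By (1), $p'_j=p_j$. So the packing contains $H_{(x,p)}$, which covers the output $(p,x)$.

**Property (E2).** In the smaller erasers, take the packings given by (E2). Add the copies $H_{(x,p)}$ for $x\in D$. They avoid the erased vertices. They are pairwise disjoint because each map $x\mapsto\nu_j(x,p)$ is injective. Cover the remaining anchors by their idle copies.

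**Size.** The costs satisfy $c_1=n$ and $c_t\le2\kappa n+\kappa\sum_{i<t}c_i$, which gives the stated bound. A pair $(y,M)\in\Sigma$ occurs in some $\nu_j(x,p)$ exactly when $y-p_j\in Q$ and $M=M(y-p_j,p)$. This test takes $\mathrm{polylog}(q)$ gates. Activating an anchor additionally needs one bit of $D$. So the circuit size satisfies the same recurrence, with a polylogarithmic factor in the first term. ∎

### 3.4 Reading a table

**Lemma 8.** For every $T:Q^d\to\{0,1\}$ one can construct a device $\Gamma_T$, with terminal sets $W(a)$ for $a\in Q^d$, such that $\Gamma_T-W(a)$ has a full packing if and only if $T(a)=1$. Moreover:

- the cost of $\Gamma_T$ and the size of a circuit computing $W(a)$ from $a$ are $O(q^{m+2d^3})$;
- an anchor and a colour-$d$ vertex lie together in at most one copy.

*Proof.* Define a base graph as follows. Its anchors are the elements $a_1\in Q$. For $j\ge2$, its colour-$j$ vertices are the sequences $(a_2,\dots,a_j)\in Q^{j-1}$. For each edge $ij$ of $H$ with $i<j$:

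- if $i\ge2$, join each colour-$j$ vertex to its prefix of colour $i$;
- if $i=1$ and $j<d$, join the two colour classes completely;
- if $i=1$ and $j=d$, join $a_1$ to $(a_2,\dots,a_d)$ exactly when $T(a_1,\dots,a_d)=1$.

Every $j<d$ has a larger neighbour. So in any copy in the base graph, $u_2,\dots,u_{d-1}$ are prefixes of $u_d$. These copies therefore correspond bijectively to the tuples $a$ with $T(a)=1$.

Give every anchor an idle copy. For $j=2,\dots,d$, identify colour class $j$ with the outputs of a new eraser of order $j-1$. By Lemma 4, every copy is idle, lies in the base graph, or lies in an eraser.

Let $W(a)$ activate $a_1$ and, for each $j\ge2$, erase

$$\{(a_2,\dots,a_{j-1})\}\times(Q\setminus\{a_j\}).$$

In a full packing, $a_1$ is covered by a base copy that avoids the erased vertices. By induction on $j$, its colour-$j$ vertex is $(a_2,\dots,a_j)$. Hence $T(a)=1$. Conversely, if $T(a)=1$, combine that base copy with the packings from (E2) and the idle copies of the other base anchors.

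The size bounds follow from Lemma 7. Finally, a non-idle copy is either a base copy or some $H_\omega$ in one of the graphs $R_t$. Each anchor belongs to just one of these graphs. In both cases, the anchor and the colour-$d$ vertex determine the copy. ∎

### 3.5 Proof of Theorem 1

We may assume $\varepsilon<1$. Take $\tau$ strings of length $s$ and put $q=\max(2,\lceil\tau^{1/(md)}\rceil)$. Index the strings, with repetitions if necessary, as $\varphi_a$ for $a\in Q^d$.

For $i\le s$ and $c\in\{0,1\}$, let $T_{i,c}(a)=1$ exactly when bit $i$ of $\varphi_a$ is $c$. Let $\Gamma$ be the disjoint union of the $2s$ devices $\Gamma_{T_{i,c}}$.

Define a verifier on the terminals of $\Gamma$. It guesses $a\in Q^d$, a string $\varphi$ of length $s$, and a truth assignment. It checks that:

- $\varphi$ is a formula satisfied by the assignment;
- $W$ consists exactly of the sets $W(a)$ in the devices $\Gamma_{T_{i,\varphi(i)}}$, $i\le s$.

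For such a guess, $\Gamma-W$ has a full packing if and only if $\varphi=\varphi_a$.

Apply Lemma 5, and let $k$ be the number of anchors of the resulting graph $G$. Then $(G,k)$ is a yes-instance exactly when some input formula is satisfiable. Moreover,

$$k\le q^{m+2d^3}\mathrm{poly}(s)\le\tau^{(1+2d^3/m)/d}\,\mathrm{poly}(s).$$

Choose $m$ so that $(1+2d^3/m)(1-\varepsilon/d)<1$. A compression of these instances to $O(k^{d-\varepsilon})$ bits then satisfies the hypothesis of Fact A. This proves (a).

Part (b) follows by writing the kernel as an edge list or as an adjacency matrix.

For (c), Lemmas 5 and 8 show that an $N$-vertex subgraph of $G$ contains only $O(kN)$ copies. Listing their vertex sets gives an equivalent $d$-Set Packing instance with $O(kN\log N)$ bits. If $N=O(k^{d-1-\varepsilon})$, this is $O(k^{d-\varepsilon/2})$, and the argument for (a) applies with $\varepsilon/2$. ∎

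## 4. Deterministic kernels

From now on $H$ is any connected graph with $d\ge3$ vertices. An *$H$-factor* is a packing that covers every vertex.

Our kernels store the $O(k^d)$ relevant sets as tables, written into the edges of a small graph or hypergraph. A circuit guesses $k$ table entries and checks that they are disjoint. We treat both settings together: a *factor* means an $H$-factor of a graph, or a perfect matching of a $d$-uniform hypergraph.

### 4.1 Letting a circuit choose an induced subgraph

**Lemma 9.** Let $\Gamma$ be a graph or a $d$-uniform hypergraph, and let $\Phi$ be a verifier on $V(\Gamma)$. One can construct a structure of the same kind with $O(|\Phi|)$ vertices that has a factor if and only if $\Gamma[W]$ has a factor for some accepted $W$.

The number $N$ of output vertices will be divisible by $d$. So the output is a packing instance with parameter $N/d$.

*Proof.* **Step 1: exact cover.** We adapt the standard reduction from 3-SAT to 3-dimensional matching. For each variable in the formula of $\Phi$, take an even cycle on new elements, of length proportional to one plus its number of occurrences. Label its edges alternately *true* and *false*, and regard them as sets. We enlarge some of these sets, each at most once.

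- Create an element $c$ for each clause. For each literal of the clause, create an element $o$ and the sets $\{o\}$ and $\{o,c\}$. Add $o$ to an edge of the variable's cycle whose label falsifies the literal.
- Add each $v\in V(\Gamma)$ to a false edge of its own cycle.

Let $J$ be the set of new elements. An exact cover of a cycle uses all its true edges or all its false edges. A clause element can then be covered exactly when the clause is satisfied. So $W$ is accepted if and only if $J\cup(V(\Gamma)\setminus W)$ can be partitioned into our sets.

**Step 2: uniformity.** Pad every set to size $d$ with private dummy elements. Take $d$ disjoint replicas of the whole construction, including $\Gamma$. For every dummy, add the set of its $d$ replicas. Let $\mathcal S$ be the resulting family, $\Gamma'$ the union of the replicas of $\Gamma$, and $J'$ the set of all other elements.

Then $\Gamma[W]$ has a factor for some accepted $W$ if and only if:

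> (∗) Some disjoint members of $\mathcal S$ cover $J'$, and the part of $\Gamma'$ they leave uncovered has a factor.

For one direction, use the same solution in every replica and cover the unused dummies by their $d$-sets. For the other, restrict to the first replica. In the hypergraph case, we finish by outputting $\mathcal S\cup E(\Gamma')$.

**Step 3: graphs.** We use a gadget in the style of Kirkpatrick and Hell [15]. An *end-block* of $H$ is a block containing at most one cut vertex; a bridge counts as a block. Let $A$ be the vertex set of a smallest end-block, and let $v\in A$ be a non-cut vertex.

A *switch* between two vertices, its *tips*, has a new *interior* isomorphic to $H-v$. Each tip is joined to the interior as $v$ is joined to $H-v$. The interior has no other neighbours.

*Claim.* In every $H$-factor, one copy covers the whole interior and exactly one tip.

Every copy meeting the interior contains a tip. If only one copy meets the interior, the claim follows.

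Otherwise two copies, with one tip each, split the interior into nonempty parts $I_1$ and $I_2$. Since $|I_i|\le d-2$, each of these copies has a vertex outside the switch, and its tip is a cut vertex of that copy. So $I_i$ together with the tip contains an end-block of the copy. This gives $|I_i|\ge|A|-1$ for both $i$.

In particular $H$ has a cut vertex, so $A$ contains a cut vertex $c$. One part, say $I_1$, avoids $c$. Every vertex of $I_1$ is reachable from its tip through $I_1$, so $I_1\subseteq A\setminus\{v,c\}$. This contradicts $|I_1|\ge|A|-1$ and proves the claim.

Now start from $\Gamma'$ and the isolated vertices $J'$. For each $S\in\mathcal S$, add a new copy $H_S$ of $H$, and $d$ switches pairing its vertices with the elements of $S$.

Given a factor, remove the copies that cover the interiors. What remains is a factor of an induced subgraph of the disjoint union of $\Gamma'$, $J'$ and the graphs $H_S$. So no vertex of $J'$ remains, and each $H_S$ remains entirely or not at all. If $H_S$ remains, its switches took every element of $S$. Otherwise they took none. The sets $S$ for which $H_S$ remains therefore satisfy (∗).

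Conversely, a solution of (∗) gives a factor by setting the switches in this way. ∎

### 4.2 Reduction to table lookups

Let $T_1,\dots,T_g:[L]\to\{0,1\}$ be tables. A *query* consists of a set $A\subseteq[g]$ and an address $a_\alpha\in[L]$ for each $\alpha\in A$. It is *true* if $T_\alpha(a_\alpha)=1$ for all $\alpha\in A$.

A *tester* is a graph or hypergraph $\Gamma$, with a verifier on $V(\Gamma)$ that takes a query as additional input. We require that the query be true if and only if $\Gamma[W]$ has a factor for some $W$ accepted with that query. The *size* of the tester is the size of the verifier. Testers for separate groups of tables combine by disjoint union, and their sizes add up to a constant factor.

**Lemma 10.** Suppose one can construct testers of size $\sigma\ge k$ for any $O(k)$ tables of length $k^{d-1}$. Then $d$-Set Packing reduces to deciding whether a graph, or respectively a hypergraph, on $\tilde O(\sigma)$ vertices has a factor.

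*Proof.* By Fact B, assume there are $O(k^d)$ sets, and discard elements in no set. Compute a maximal family of disjoint sets. If it has at least $k$ members, output a trivial yes-instance. Otherwise its union $C$ has fewer than $dk$ elements and meets every set.

Assign each set to one of its elements in $C$. Split the sets assigned to each element into *rows* of at most $L=k^{d-1}$ sets. There are $O(k)$ rows. The sets in a row share an element, so a solution uses at most one set from each row.

Encode each position in a row by $\rho=O(\log k)$ bits: a flag saying whether it holds a set, followed by the names of the $d$ elements. For every $i\le\rho$ and $c\in\{0,1\}$, build a tester for the tables

$$T_\alpha(a)=1\iff\text{bit $i$ at position $a$ of row $\alpha$ equals $c$.}$$

Let $\Gamma$ be the disjoint union of these $2\rho$ testers.

The verifier guesses a set $A$ of $k$ rows and, for each $\alpha\in A$, an address $a_\alpha$ and a string $w_\alpha\in\{0,1\}^\rho$. It checks that all flags are set and that the $dk$ names are distinct. With a sorting network [3], this takes $\tilde O(k)$ gates. It then runs tester $(i,c)$ on the rows $\{\alpha\in A:w_\alpha(i)=c\}$ with the guessed addresses.

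All these queries are true exactly when each $w_\alpha$ is the string stored at position $a_\alpha$ of row $\alpha$. So some accepted $W$ induces a structure with a factor exactly when there are $k$ disjoint sets. Apply Lemma 9. ∎

**Lemma 11.** A single table of length $L$ has a hypergraph tester of size $\tilde O(L^{1/d})$. For every connected $H$, it has a graph tester of size $\tilde O(L^{1/2})$.

*Proof.* Pad the table with zeros as needed. On the empty query, accept only $W=\emptyset$.

For hypergraphs, view addresses as elements of $[h]^d$, where $h=\lceil L^{1/d}\rceil$. The 1-entries form a $d$-partite hypergraph on $dh$ vertices. Accept only the $d$ vertices of the queried address.

For graphs, view addresses as elements of $[h]^2$, where $h=\lceil\sqrt L\rceil$. Fix an edge $xy$ of $H$. In $H-xy$, replace $x$ and $y$ by non-adjacent twins $x_1,\dots,x_h$ and $y_1,\dots,y_h$. Join $x_i$ to $y_j$ exactly when $T(i,j)=1$. On address $(i,j)$, accept only $W=(V(H)\setminus\{x,y\})\cup\{x_i,y_j\}$. This set induces $H$ if the entry is 1, and $H-xy$ otherwise. ∎

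Using one tester per table, Lemmas 10 and 11 give $\tilde O(k\cdot k^{(d-1)/d})$ elements and $\tilde O(k\cdot k^{(d-1)/2})$ vertices, respectively. H-Packing becomes $d$-Set Packing when we list all copies. **This proves Theorem 2(c) and the deterministic part of Theorem 3.**

### 4.3 Many lookups in one graph

To reach the exponent $d/2$, different tables must share vertices. The next lemma prevents simultaneous lookups from colliding. Its proof adapts Dvir's polynomial method for Kakeya sets [10].

**Lemma 12.** For $g\ge2$ one can compute a prime $b$, an integer $r$ with $b^{r+1}=g^{1+o(1)}$, and a set $X\subseteq\mathbb F_b^r$ of size $g$, with the following property. For every $A\subseteq X$ and all vectors $j_\alpha\in\mathbb F_b^r$, the lines

$$\Lambda_\alpha=\{(s,\ j_\alpha+s\alpha):s\in\mathbb F_b\}\subseteq\mathbb F_b^{r+1},\qquad\alpha\in A,$$

have distinct representatives.

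*Proof.* Put $r=\lceil\sqrt{\log_2g}\rceil$ and $\ell=\lceil g^{1/r}\rceil$, and choose a prime $b\in[r\ell,2r\ell]$. Then $b^{r+1}\le(4r)^{r+1}g^{1+1/r}=g^{1+o(1)}$. Let $X$ consist of $g$ points of the grid $\{0,\dots,\ell-1\}^r$, and put $\Delta=r(\ell-1)<b$.

Interpolation on the grid gives, for each $\alpha\in X$, a polynomial $f_\alpha$ of degree at most $\Delta$ that equals 1 at $\alpha$ and 0 on the rest of $X$. Let $F_\alpha(s,u)=s^\Delta f_\alpha(u/s)$ be its homogenization. For $\alpha'\in A$, the polynomial $F_\alpha(s,j_{\alpha'}+s\alpha')$ has degree at most $\Delta$ in $s$. Its coefficient of $s^\Delta$ is $f_\alpha(\alpha')$.

Let $A'\subseteq A$, and let $P$ be the union of the lines indexed by $A'$. Suppose $\sum_{\alpha\in A'}c_\alpha F_\alpha$ vanishes on $P$. For each $\alpha'\in A'$, its restriction to $\Lambda_{\alpha'}$ has $b>\Delta$ roots. So its coefficient of $s^\Delta$, which is $c_{\alpha'}$, is zero.

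Thus the $F_\alpha$ with $\alpha\in A'$ are linearly independent as functions on $P$, and $|P|\ge|A'|$. Hall's theorem finishes the proof. ∎

**Lemma 13.** If $H$ is 2-connected, then any $g\ge2$ tables of length $L$ have a graph tester of size $g^{o(1)}\,\tilde O(g^2+\sqrt{gL})$.

*Proof.* Index the tables by the set $X$ of Lemma 12. Put $Y=\mathbb F_b^{r+1}$ and $h=\lceil\sqrt{L/g}\,\rceil$. Since $b^r\ge g$, we may write addresses in mixed radix as triples $(j,\gamma,\gamma')\in\mathbb F_b^r\times[h]\times[h]$, padding the tables with zeros.

**The graph.** Fix an edge $xy$ of $H$. The graph $\Gamma$ contains:

- a vertex $x(\alpha,\gamma)$ for each $\alpha\in X$ and $\gamma\in[h]$;
- a vertex $y(\beta,\gamma')$ for each $\beta\in Y$ and $\gamma'\in[h]$;
- a graph $Z(\alpha,\beta)$ isomorphic to $H-\{x,y\}$, for each $\alpha\in X$ and $\beta\in Y$.

Join every $x(\alpha,\gamma)$ to every $Z(\alpha,\beta)$ as $x$ is joined to $H-\{x,y\}$. Likewise join every $y(\beta,\gamma')$ to every $Z(\alpha,\beta)$ as $y$ is joined. Finally, for $\beta=(s,u)$, join $x(\alpha,\gamma)$ to $y(\beta,\gamma')$ exactly when

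$$T_\alpha(u-s\alpha,\gamma,\gamma')=1.$$

**The verifier.** Let the queried addresses be $(j_\alpha,\gamma_\alpha,\gamma'_\alpha)$ for $\alpha\in A$. The verifier guesses points $\beta_\alpha\in\Lambda_\alpha$ and checks that they are distinct. Lemma 12 guarantees that such a guess exists. Write

$$x_\alpha=x(\alpha,\gamma_\alpha),\qquad y_\alpha=y(\beta_\alpha,\gamma'_\alpha),\qquad Z_\alpha=V(Z(\alpha,\beta_\alpha)).$$

The verifier checks that $W=\bigcup_{\alpha\in A}(Z_\alpha\cup\{x_\alpha,y_\alpha\})$.

To implement this, test whether $\alpha\in A$ and $\beta_\alpha=\beta$ for every pair $(\alpha,\beta)$. For each $\beta$, check that at most one $\alpha$ matches, and record its value $\gamma'_\alpha$. Each vertex then needs only polylogarithmically many further gates. The total is $\tilde O(g|Y|+h|Y|)$, as required.

**Correctness.** The edge $x_\alpha y_\alpha$ exists exactly when the queried entry of $T_\alpha$ is 1. So a true query gives a factor of $\Gamma[W]$.

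Conversely, suppose $\Gamma[W]$ has a factor. Since the points $\beta_\alpha$ are distinct, the only neighbours of $Z_\alpha$ in $W\setminus Z_\alpha$ are $x_\alpha$ and $y_\alpha$.

Let $K$ be a copy in the factor that meets $Z_\alpha$. Since $|Z_\alpha|=d-2$, it has a vertex outside $Z_\alpha\cup\{x_\alpha\}$. If it missed $y_\alpha$, then $K-x_\alpha$ would be disconnected, contradicting 2-connectivity. So $K$ contains $y_\alpha$, and by symmetry also $x_\alpha$.

Hence only one copy meets $Z_\alpha$, and its vertex set is $Z_\alpha\cup\{x_\alpha,y_\alpha\}$. This set spans $|E(H)|$ edges only if $x_\alpha y_\alpha$ is present. So the query is true. ∎

For $d\ge4$, apply Lemma 13 to all the tables at once, with $g=\Theta(k)$ and $L=k^{d-1}$. The size is $k^{o(1)}(k^2+k^{d/2})=k^{d/2+o(1)}$.

For the triangle, split the tables into $O(k^{1/3})$ groups of $g=\lceil k^{2/3}\rceil$ tables. Here $L=k^2$, so each group costs $k^{4/3+o(1)}$, for a total of $k^{5/3+o(1)}$.

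**By Lemma 10, this proves Theorem 2(a) and the deterministic part of Theorem 2(b).**

## 5. Randomized kernels

### 5.1 Set Packing

We use the two-level hashing of Fredman, Komlós and Szemerédi [13], in the form that Sheng and Xiao [20] applied to Hitting Set.

Let $\mathcal F$ be a family of $d$-subsets of $U$. Put $\lambda=\lceil\log_2(6dk)\rceil$. Let $B$ and $\mu$ be the least powers of two with $B\ge\max(1,dk/\lambda)$ and $\mu\ge36\lambda^2$. Choose independent, uniformly random functions

$$f_0:U\to[B],\qquad f_1,\dots,f_\lambda:U\to[\mu].$$

Call $f_0(u)$ the *bucket* of $u$. Every choice $\pi:[B]\to[\lambda]$ of one function per bucket defines a map

$$h_\pi(u)=\big(f_0(u),\ i,\ f_i(u)\big),\qquad\text{where } i=\pi(f_0(u)).$$

Let $\Gamma$ have vertex set $[B]\times[\lambda]\times[\mu]$, of size $O(k\log^2k)$. Its hyperedges are all the $d$-element sets of the form $h_\pi(F)$ with $F\in\mathcal F$. Each $F$ has at most $\lambda^d$ images, so $\Gamma$ can be constructed in polynomial time.

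The verifier accepts $W$ if $|W|=dk$ and any two vertices of $W$ with the same first coordinate have the same second coordinate. Counting has linear-size circuits, so the verifier has size $O(k\log^2k)$. We output the hypergraph given by Lemma 9.

**Soundness.** Suppose an accepted $W$ is partitioned into hyperedges $h_{\pi_1}(F_1),\dots,h_{\pi_k}(F_k)$. If $u\in F_i\cap F_j$ with $i\ne j$, acceptance forces $\pi_i(f_0(u))=\pi_j(f_0(u))$. Then $h_{\pi_i}(u)=h_{\pi_j}(u)$, a contradiction. So $F_1,\dots,F_k$ are disjoint.

**Completeness.** Fix a solution, and let $S$ be its union, so $|S|=dk$. A given bucket receives at least $6\lambda$ elements of $S$ with probability at most

$$\binom{dk}{6\lambda}B^{-6\lambda}\le(e/6)^{6\lambda}\le2^{-\lambda}.$$

If it receives fewer, each $f_i$ is injective on those elements with probability at least $1/2$. All $\lambda$ functions then fail with probability at most $2^{-\lambda}$.

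Since $B\le dk$, every bucket has a suitable function with probability at least $1-2dk\,2^{-\lambda}\ge2/3$. In that case some $h_\pi$ is injective on $S$. The set $W=h_\pi(S)$ is then accepted, and $\Gamma[W]$ has a perfect matching.

**This completes the proof of Theorem 3.** ∎

### 5.2 Triangles

Apply Section 5.1 to the family of triangles of the input graph. We obtain a 3-uniform hypergraph $\mathcal K$ on $N=O(k\log^2k)$ vertices, and must decide whether it has a perfect matching.

Give the vertices $w$ of $\mathcal K$ distinct labels $(w',w'')\in[h]^2$, where $h=\lceil\sqrt N\rceil$. Build a tripartite graph $\Gamma$ with vertices $x(u,i)$, $y(u,i)$ and $z(u)$, for $u\in V(\mathcal K)$ and $i\in[h]$. We say that these vertices *belong to* $u$. The edges are as follows.

- Join $z(w)$ to all vertices $x(u,w')$ and all vertices $y(v,w'')$.
- Join $x(u,i)$ to $y(v,j)$ if $(i,j)$ is the label of a vertex $w$ with $\{u,v,w\}\in E(\mathcal K)$.

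The triangles of $\Gamma$ are exactly the triples $\{x(u,w'),y(v,w''),z(w)\}$ with $\{u,v,w\}\in E(\mathcal K)$.

Let the verifier accept $W$ if, for each $u$, exactly one vertex of $W$ belongs to $u$. It has size $O(N^{3/2})$.

A triangle factor on an accepted set gives a perfect matching of $\mathcal K$. Conversely, given a perfect matching, order each hyperedge arbitrarily and take the corresponding triangles. Their union is an accepted set with a triangle factor.

Lemma 9 now yields a Triangle Packing instance on $O(N^{3/2})=O(k^{3/2}\log^3k)$ vertices. **This completes the proof of Theorem 2.** ∎

## 6. What remains open

We have not derandomized the two kernels of Section 5. Theorem 1 does not cover graphs with cut vertices or graphs that are not cores. Some restriction on $H$ is necessary, since stars and paths have kernels smaller than the generic one [7]. In particular, the optimal size exponents for $P_4$ and $C_4$ remain unknown.
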